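# Free orthogonal quantum group factors embed in free group factors and have finite positive 1-bounded entropy

Claude

*Autonomous unpublished manuscript*

**Abstract.** For all sufficiently large $n$, the factor $L^\infty(O_n^+)$ embeds in $L(\mathbb F_2)$, and its 1-bounded entropy is finite and at least $cn^2$. Thus a nonamenable subfactor of a free group factor need not be an interpolated free group factor, and 1-bounded entropy takes finite positive values. It also follows that infinitely many of the factors $L^\infty(O_n^+)$ are pairwise non-isomorphic, and that they have trivial fundamental group for large $n$.

## 1. Introduction

Wang's quantum group $O_n^+$ is defined by the universal $n\times n$ unitary matrix $v$ with self-adjoint entries. Let $C_r(O_n^+)\subset\mathcal L_n=L^\infty(O_n^+)$ be the operator algebras given by its Haar trace. For $n\ge3$, $\mathcal L_n$ is a nonamenable II$_1$ factor [VV].

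Vergnioux [Ve] proved that the first $L^2$-Betti number of the dual of $O_n^+$ vanishes. Brannan and Vergnioux [BV] then proved that $\mathcal L_n$ is strongly 1-bounded in the sense of Jung, hence not an interpolated free group factor. In terms of Hayes' 1-bounded entropy $h$, an isomorphism invariant of II$_1$ factors, their theorem says $h(\mathcal L_n)<\infty$ [Ha, Proposition A.16]. The best lower bound was $h(\mathcal L_n)\ge0$, from Connes embeddability [BCV]. To my knowledge, no two of the factors $\mathcal L_n$, $n\geq3$, had been distinguished.

Two general questions are related to these results.

* Does any tracial von Neumann algebra satisfy $0<h<\infty$? This is raised in [HJK1].
* Does the analogue of the Nielsen–Schreier theorem hold, so that every nonamenable subfactor of $L(\mathbb F_2)$ is an interpolated free group factor? Such a subfactor has $h>0$ by work of Hayes, Belinschi–Capitaine and Bordenave–Collins (see [HJK2]). The recently announced isomorphism of the free group factors [OA], which we do not use, does not decide this question.

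We answer both.

**Theorem.** There are constants $n_0$ and $c>0$ such that, for every $n\ge n_0$:

* **(A)** $\mathcal L_n$ embeds in $L(\mathbb F_2)$, and $C_r(O_n^+)$ embeds in the reduced free product $M_n(\mathbb C)*_rC_r^*(\mathbb F_\infty)$. Both embeddings preserve the trace.
* **(B)** $cn^2\le h(\mathcal L_n)<\infty$.

Finiteness in (B) is the theorem of [BV]. The other assertions are new.

**Corollary.**

1. $L(\mathbb F_2)$ contains nonamenable strongly 1-bounded subfactors. These are not interpolated free group factors.
2. For each $n\ge3$, there are only finitely many $m$ with $\mathcal L_m\cong\mathcal L_n$.
3. For $n\ge n_0$, the fundamental group of $\mathcal L_n$ is trivial.
4. For $n\ge n_0$, the algebra $C_r(O_n^+)$ is MF.

Items 1 and 2 follow from the Theorem and [BV]. Item 3 follows from the formula $h(M^t)=t^{-2}h(M)$ of [HJK1]. Item 4 follows from (A) and the strong asymptotic freeness of Haar unitaries and deterministic matrices [CM].

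We do not compute $n_0$, and we do not prove that all the $\mathcal L_n$ are pairwise non-isomorphic.

**Method.** We construct a unitary matrix with self-adjoint entries over $L(\mathbb F_\infty)$ by an iteration that respects the left and right $O_n^+$-symmetries. The symmetry forces the limit to have the Haar distribution. The increments are free noises that almost solve the linearized equation. We tune their variance so that the quadratic term cancels the current error. The limit stays correlated with the initial circular matrix, which gives (B).

Correcting an error through a quadratic term is Nash's idea [Na], and the Hessian descent of [MS] was another inspiration. The noises are modelled on the shift structure of the quantum Cayley tree in [Ve, §3] and on the weakly regular cocycle of [FV].

**Conventions.** Constants $C$ and $O(\cdot)$ are independent of $n$ unless a subscript says otherwise. For an $n\times n$ operator matrix $Z$, put
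$$(Z^t)_{ij}=Z_{ji},\qquad \bar Z_{ij}=Z_{ij}^*,\qquad \operatorname{tr}Z=\tfrac1n\textstyle\sum_i Z_{ii},\qquad \tau(Z)=\tau(\operatorname{tr}Z).$$
Call $Z$ *real* if $\bar Z=Z$. Recall that $\|Z^t\|\le n\|Z\|$.

## 2. Equivariant tensors and noises

### 2.1. The ambient algebra

Let $(\mathcal A,\tau)\cong L(\mathbb F_\infty)$ be generated by free circular elements, grouped into:

* $n\times n$ matrices $G,S^{(1)},S^{(2)},\dots$ with entries of variance $1/n$;
* families $c^{(k)}=(c^{(k)}_\mu)_{\mu\in[n]^2}$, $k\ge1$, of variance $1$.

A matrix has free circular entries of variance $1/n$, free from an algebra $A$, if and only if it is circular and free from $M_n(A)$. We call it *standard* over $A$. Standard matrices remain standard under transposition and under multiplication by unitaries of $M_n(A)$. The polar part $w$ of $G$ is a Haar unitary free from $M_n(\mathbb C)$. For background, see [NS].

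Let $\mathcal B$ be the $C^*$-algebra generated by the entries of $w$, the $S^{(k)}$ and the $c^{(k)}$. By the facts just recalled, $\mathcal B$ has a trace-preserving embedding in $M_n(\mathbb C)*_rC_r^*(\mathbb F_\infty)$.

### 2.2. Tensors

A *tensor of type $(a,b)$* is a matrix $y[\alpha,\lambda]$ over $\mathcal A$, with $\alpha\in[n]^a$ (the *left legs*) and $\lambda\in[n]^b$ (the *right legs*). Put
$$(y\boxtimes z)[\alpha\alpha',\lambda\lambda']=y[\alpha,\lambda]\,z[\alpha',\lambda'].$$
Then $\|y\boxtimes z\|\le\|y\|\|z\|$. Let $t=\sum e_i\otimes e_i$. An insertion of $t$ is a *cup*, and a contraction of adjacent legs by $t^*$ is a *cap*. Compositions of cups and caps span the intertwiners between the powers $v^{\boxtimes a}$ [Ba].

Give $G$ and $S^{(k)}$ type $(1,1)$, and give $c^{(k)}$ type $(0,2)$. By the free Wick formula, their joint $*$-moments are linear combinations of products of a noncrossing pairing of left legs and a noncrossing pairing of right legs. Hence there is a normal $*$-homomorphism $\Delta:\mathcal A\to\mathcal L_n\bar\otimes\mathcal A\bar\otimes\mathcal L_n$ with $(\mathrm{id}\otimes\tau\otimes\mathrm{id})\Delta=\tau$, for which the generators satisfy
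$$\Delta(y[\alpha,\lambda])=\sum v^{\boxtimes a}[\alpha,\alpha']\otimes y[\alpha',\lambda']\otimes v^{\boxtimes b}[\lambda',\lambda].$$
A tensor satisfying this identity is *equivariant*. Equivariance is preserved by $\boxtimes$, by cups and caps, and by taking entrywise adjoints while reversing the order of the legs.

An $n\times n$ matrix is equivariant if its row and column indices, in that order, are the two legs of an equivariant tensor. Such matrices are stable under adjoints, polar decomposition, and products whose summed indices are of the same kind. Those of type $(1,1)$ are also stable under transposition. *All tensors below are equivariant.*

Let $p_m$ be the Jones–Wenzl projection, onto the common kernel of all caps in $(\mathbb C^n)^{\otimes m}$. We write $p$ when the size is clear. The ranges of the $p_m$ are inequivalent irreducible representations [Ba]. The trace of an equivariant tensor is invariant in its left legs and in its right legs. So if $y=p_my$ and $z=p_{m'}z$, Schur's lemma gives
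$$\tau\big(y[\alpha,\lambda]z[\alpha',\lambda']^*\big)=\delta_{mm'}\,p_m[\alpha,\alpha']\,\rho[\lambda,\lambda']\tag{1}$$
for some intertwiner $\rho$.

Write $n=q+q^{-1}$ with $q<1$, so that $nq=1+q^2$. The rank of $p_m$ is
$$d_m=q^{-m}\frac{1-q^{2m+2}}{1-q^2}.$$
Tracing out the first or last leg of $p_m$ gives $(d_m/d_{m-1})p_{m-1}$. Let $t_r$ be the cup with $r$ legs after it. The recursions of Wenzl and Frenkel–Khovanov [FK] read
$$p_{m-1}\otimes1-p_m=\frac{d_{m-2}}{d_{m-1}}\,\iota\iota^*,\qquad \iota=(p_{m-1}\otimes1)t_0=\sum_{r=0}^{m-2}(-1)^r\frac{d_{m-2-r}}{d_{m-2}}\,t_r\,p_{m-2}.\tag{2}$$
Here $\|\iota\|\le\sqrt n$, and the $r$th coefficient has modulus at most $q^r$.

For $a,b\le m\le a+b$ we have, as in the appendix of [VV],
$$\|(p_a\otimes1)(1\otimes p_b)-p_m\|\le Cq^{a+b-m}.\tag{3}$$
Indeed, write $p_a\otimes1-p_m$ as the sum of the differences $p_{j-1}\otimes1-p_j$ for $a<j\le m$. In the $j$th difference, $1\otimes p_b$ kills the caps $t_r^*$ with $r<j+b-m-1$.

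### 2.3. Noises

Adjoin one more equivariant circular family $c$, of either of the two types, free from $\mathcal A$. Let $\mathbb E$ be the conditional expectation onto $\mathcal A$. A *noise* is an equivariant matrix $\xi$ whose entries are finite sums of terms $a c_\mu b$ with $a,b\in\mathcal A$. Define the seminorm
$$\|\xi\|_\sharp^2=\sup\tau(P\xi H\xi^*),$$
where $P,H$ range over positive equivariant matrices over $\mathcal A$ of trace $1$, with indices of the matching kinds. Then $\|\mathbb E(\xi^*\xi)\|\le\|\xi\|_\sharp^2$, and $\|a\xi b\|_\sharp\le\|a\|\|\xi\|_\sharp\|b\|$ for equivariant matrices $a,b$. An equivariant standard matrix has seminorm $1$.

In an *adapted sequence*, the $k$th term is realized by substituting for $c$ a previously unused family of §2.1. Its coefficients depend only on $G$ and the families used earlier, and $\mathbb E$ denotes expectation onto those. The *size* of a polynomial in $c,c^*$ is the sum, over its monomials, of the products of the norms of the coefficients.

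**Lemma 1.**

(a) An adapted sequence of noises satisfies $\|\sum\xi_k\|\le2(\sum\|\xi_k\|_\sharp^2)^{1/2}$.

(b) If $Q_1,\dots,Q_N$ is an adapted sequence of matrices with homogeneous quadratic entries of size at most $\Omega$, then $\|\sum(Q_k-\mathbb EQ_k)\|\le C_n\Omega\sqrt N$.

*Proof.* (a) We adapt the moment argument of [BS]. Put $Y=\xi_1+\dots+\xi_{k-1}+\sqrt s\,\xi_k$ and $m_j=\tau((YY^*)^j)$. Let $\xi$ be the copy of $\xi_k$ built on $c$. The free Itô formula gives
$$\frac{dm_j}{ds}=j\sum_{a+b=j-1}\tau\big((YY^*)^a\xi(Y^*Y)^b\xi^*\big)\le j\|\xi_k\|_\sharp^2\sum_{a+b=j-1}m_am_b,$$
because $Y$ is equivariant. By induction on $j$, the moment $m_j$ of the full sum is at most the $j$th Catalan number times $(\sum\|\xi_k\|_\sharp^2)^j$. Let $j\to\infty$.

(b) Realize the successive families as unit-time increments of free Brownian motions. By the Itô formula, each entry of the sum is a sum of $O(n^2)$ stochastic integrals over $[0,N]$, with adapted biprocesses of norm at most $C\Omega$. Apply the Biane–Speicher inequality $\|\int U_s\,\sharp\,dS_s\|\le2\sqrt2(\int\|U_s\|^2ds)^{1/2}$ [BS, Theorem 3.2.1]. ∎

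**Lemma 2.** Let $x_m=p_mx_m$ be finitely many tensors, and let $\eta_m$ be tensors with entries in the span of the spaces $c_\mu\mathcal A$. Consider the noise
$$\xi_{ab}=\sum_{m,\alpha,\nu}x_m[\alpha,\nu]^*\,\eta_m[\alpha,\nu;a,b],$$
where the legs $a,b$ of $\eta_m$ come after $\alpha,\nu$. Assume either that $a$ is a right leg, or that $a$ is a left leg and $p_{m+1}$ fixes the legs $\alpha a$ of $\eta_m$. Then
$$\|\xi\|_\sharp^2\le2\sum_m\frac{\|x_m\|^2\|\Gamma_m\|}{d_m},\qquad \Gamma_m[b,b']=\sum_{\alpha,\nu,a}\mathbb E\big(\eta_m[\alpha,\nu;a,b]^*\eta_m[\alpha,\nu;a,b']\big).$$
If $a$ is a right leg and $(1-\epsilon)p_m\le x_m^*x_m\le(1+\epsilon)p_m$ for all $m$, then $(1-\epsilon)s\le\mathbb E(\xi\xi^*)\le(1+\epsilon)s$ for some scalar $s$.

*Proof.* We may apply $p_m$ to the legs $\alpha$ of $\eta_m$. This leaves $\xi$ unchanged and decreases $\Gamma_m$. Fix an equivariant $H\ge0$ of trace $1$. By (1), different $m$ give no cross terms in $\mathbb E(\xi H\xi^*)$. The positive scalar matrix $\tau(\eta_mH\eta_m^*)$, indexed by $(\alpha,\nu,a)$, has trace at most $n\|\Gamma_m\|$.

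In the first case this matrix is $p_m\otimes\rho$ with $\rho$ a positive intertwiner. Its contribution to $\mathbb E(\xi H\xi^*)_{aa'}$ is
$$\sum_{\nu,\nu'}\rho[\nu a,\nu'a']\,(x_m^*x_m)[\nu,\nu'].$$
This depends positively on $x_m^*x_m$. It is therefore at most $\|x_m\|^2\operatorname{Tr}_\nu\rho$, and $\operatorname{Tr}_\nu\rho$ is a scalar bounded by $\|\Gamma_m\|/d_m$. Replacing $x_m^*x_m$ by $p_m$ also gives a scalar, which proves the last assertion.

In the second case the matrix is $p_{m+1}\otimes\rho\le1\otimes\rho$. The contribution is at most $\|x_m\|^2\operatorname{Tr}\rho\le n\|x_m\|^2\|\Gamma_m\|/d_{m+1}$, and $d_{m+1}\geq nd_m/2$. ∎

## 3. An approximate solution

**Proposition 3.** Let $0<\varepsilon_0<1$. There is $c_1>0$ such that, for all large $n$, there is a real equivariant $X\in M_n(\mathcal B)$ of type $(1,1)$, not involving the families $c^{(k)}$, with
$$\|X^*X-1\|\le\varepsilon_0,\qquad \operatorname{Re}\tau(G^*X)\ge c_1.$$

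*Proof.* **The starting point.** We first show $\|\bar w\|\le2$. In $L^2(M_n(\mathbb C)*L(\mathbb Z))$, let $P_+$ and $P_-$ project onto the reduced words beginning with a positive, respectively negative, power of $w$. Then $w=P_+w+wP_-$, and $P_\pm aP_\pm=\operatorname{tr}(a)P_\pm$ for $a\in M_n(\mathbb C)$. Accordingly $w^t=\sum e_{ij}we_{ij}$ splits as $Y_++Y_-$, with
$$Y_+^*Y_+=\tfrac1n\sum e_{ji}w^*P_+we_{ij}\le1.$$
Likewise $Y_-Y_-^*\le1$.

**One increment.** Let $u$ be an equivariant unitary of type $(1,1)$ with $\|\bar u\|\le5$. Let $S$ be the adjoined family, of type $(1,1)$, and fix an integer $L$. Put
$$Z_0=S,\qquad Z_{l+1}=-uZ_l^tu,\qquad \xi=L^{-1/2}\sum_{l<L}Z_l,\qquad\delta=\frac{\xi-u\xi^*u}{\sqrt2}.$$
Every $Z_l$ is standard over $\mathcal A$, and $u^*\delta$ is skew-adjoint. Put $\zeta=\xi+u\xi^tu=L^{-1/2}(Z_0-Z_L)$. Then $\sqrt2\,\delta=\xi+\bar\xi-u\zeta^*u$. Hence $\delta-\bar\delta$ is the sum of a noise and the adjoint of a noise, both of seminorm $O(L^{-1/2})$.

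We claim that, for large $n$,
$$\mathbb E(\delta u^*\delta)=-\tfrac12\mathbb E(\xi\xi^*u+u\xi^*\xi)=-u+r,\qquad\|r\|+\|\bar r\|\le C_L/n.\tag{4}$$
Since $Z_k$ is standard, $\mathbb E(Z_k^*Z_{k+l})=\mathbb E(S^*Z_l)$, and similarly in the other order. The terms with $l=0$ give $-u$. For $l\ge1$, with $\alpha_l=i$ and $\lambda_l=j$,
$$(Z_l)_{ij}=(-1)^l\sum u_{\alpha_l\lambda_{l-1}}\cdots u_{\alpha_1\lambda_0}\,S_{\alpha_0\lambda_0}\,u_{\alpha_0\lambda_1}\cdots u_{\alpha_{l-1}\lambda_l}.$$
Pairing $S$ with $S^*$ gives a factor $1/n$ and replaces one of the two words by its trace.

Now $\tau(u^{\boxtimes l})$ vanishes for odd $l$, and otherwise equals $\sum\gamma_{\pi\rho}|\pi\rangle\langle\rho|$, summed over noncrossing pairings. It is a contraction, and the vectors $n^{-l/4}|\pi\rangle$ are asymptotically orthonormal as $n\to\infty$. Thus $|\gamma_{\pi\rho}|\le C_ln^{-l/2}$.

Consequently each of $u\mathbb E(S^*Z_l)$, $u\mathbb E(Z_l^*S)$, $\mathbb E(Z_lS^*)u$ and $\mathbb E(SZ_l^*)u$ is a combination of $C_l$ matrices
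$$A(z_0\boxtimes\dots\boxtimes z_l)B^*,\qquad z_k\in\{u,\bar u\},$$
with coefficients $O_l(n^{-1-l/2})$. Here $A$ and $B$ contract all legs but one in pairs, so each has norm $n^{l/4}$. The entrywise adjoints have the same form. This proves (4).

**Iteration.** Start from $u_0=w$. For $k<N$, put $u_{k+1}=u_k\exp(\sqrt s\,u_k^*\delta_k)$, where $s=T/N$ and each step uses a fresh family. By (4),
$$u_{k+1}=(1-\tfrac s2)u_k+\sqrt s\,\delta_k+\tfrac s2r_k+s(Q_k-\mathbb EQ_k)+O_{n,L}(s^{3/2}),$$
with $Q_k$ quadratic of size $O_{n,L}(1)$. Solve this linear recursion and apply Lemma 1. As long as the preceding terms satisfy $\|\bar u_j\|\le5$,
$$\|u_k-\bar u_k\|\le3e^{-ks/2}+CL^{-1/2}+C_L/n+O_{n,L,T}(\sqrt s).$$
Choose $T$ and $L$ large in terms of $\varepsilon_0$, then $n$ large, then $s$ small. By induction $\|\bar u_k\|\le5$ throughout, and $\|u_N-\bar u_N\|\le\varepsilon_0/2$.

The matrix $X=(u_N+\bar u_N)/2$ therefore satisfies the first inequality. The recursion also gives
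$$\tau(G^*X)=\tfrac12e^{-T/2}\tau(G^*(w+\bar w))+O_L(1/n)+O_{n,L,T}(\sqrt s).$$
Finally $\tau(G^*w)=\tau(|G|)=8/(3\pi)$, while $\tau(G^*\bar w)=0$ by the symmetry $G\mapsto iG$. ∎

## 4. The correction step

For real $X$, the linearization of $X^tX$ is $\Lambda\xi=X^t\xi+\xi^tX$.

**Proposition 4.** There are absolute constants $\varepsilon_1>0$ and $n_1$ with the following property. Let $n\ge n_1$ and $0<\varepsilon\le\varepsilon_1$. Let $X$ be real and equivariant of type $(1,1)$, and suppose $D=X^tX-1$ has norm at most $\varepsilon$. Then there is a noise $\xi$ such that, with $\delta=(\xi+\bar\xi)/\sqrt2$ and $\kappa=\varepsilon^{-1/8}$,
$$\|\xi\|_\sharp+\|\xi^t\|_\sharp\le C,\qquad\|\Lambda\xi\|_\sharp\le C\varepsilon,\qquad\|\mathbb E(\delta^*\delta)-1+\kappa D\|\le\frac{\kappa\varepsilon}{20}.$$
Its coefficients lie in $C^*(X_{ij})$, and its size is bounded in terms of $n$ and $\varepsilon$.

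The proof occupies this section. The adjoined family $c$ now has type $(0,2)$.

### 4.1. Long words

Let $u$ be the unitary polar part of $X$, so that $\|u-X\|\le\varepsilon$. Since $X^tX$ and $XX^t$ are within $\varepsilon$ of $1$,
$$\|(u\boxtimes u)t-t\|+\|t^*(u\boxtimes u)-t^*\|\le C\varepsilon\|t\|.$$
This gives the **cup rule**: a cup or cap on two consecutive letters $u$ passes to their other side with relative error $O(\varepsilon)$. The resulting term vanishes if the cup or cap then meets a Jones–Wenzl projection.

By (2) and the cup rule, uniformly in $m$,
$$\|\iota^*u^{\boxtimes m}p_m\|+\|p_mu^{\boxtimes m}\iota\|\le C\sqrt n\,\varepsilon.\tag{5}$$
Put $U_m=p_mu^{\boxtimes m}p_m$. Equations (2) and (5) give
$$U_m^*U_m=p_m(U_{m-1}\boxtimes u)^*(U_{m-1}\boxtimes u)p_m+O(\varepsilon^2).$$
Since $u$ is unitary, induction gives $U_m^*U_m=p_m+O(m\varepsilon^2)$. The same holds for $U_mU_m^*$. Thus, for $m\le4/\varepsilon$,
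$$\|U_m^*U_m-p_m\|\le C\varepsilon,\qquad\|[p_m,u^{\boxtimes m}]\|\le C\sqrt\varepsilon.\tag{6}$$

Define
$$x_m=p_m(u^{\boxtimes(m-1)}\boxtimes X)p_m,\qquad \mathbf x_m[\alpha,\lambda]=q\sqrt n\sum_{\mu\in[n]^2}x_m[\alpha,\mu\lambda]^*c_\mu .$$
Then $x_m=U_m+O(\varepsilon)$. By (1) and (6),
$$\mathbb E\big(\mathbf x_m[\alpha,\lambda]^*\mathbf x_{m'}[\alpha',\lambda']\big)=\delta_{mm'}\,(1+O(\varepsilon))\,\frac{q^2n}{d_{m-2}}\,p_m[\alpha,\alpha']\,p_{m-2}[\lambda,\lambda'],\tag{7}$$
where the scalar $1+O(\varepsilon)$ depends only on $m$.

### 4.2. Waves

A *pattern* is a tensor $z$ of type $(a,b)$ with *excess* $a-b\in\{0,2,4\}$. Put $|z|=n^{-(a-b)/4}\|z\|$. In every formula, $z$ is padded to $u\boxtimes\dots\boxtimes u\boxtimes z$ so that it has the required number of legs. Projections, cups and caps are applied after padding.

For patterns $y,e,b$ of excess $0,2,4$ respectively, define the following noises. Repeated indices are summed.
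$$\begin{aligned}
F_m(y)_{ij}&=\mathbf x_m[\alpha i,\lambda]\,y[\alpha,\lambda j],&\qquad F'_m(y)_{jk}&=\mathbf x_m[\alpha,\lambda]\,y[\alpha,\lambda jk],\\
J_m(e)_{ij}&=\mathbf x_m[\alpha,\lambda]\,(pep)[\alpha i,\lambda j],& J'_m(e)_{jk}&=\mathbf x_m[\alpha,\lambda j]\,e[\alpha,\lambda k],\\
B_m(b)_{ij}&=\mathbf x_m[\alpha,\lambda j]\,(pb)[\alpha i,\lambda],& B'_m(b)_{jk}&=\mathbf x_m[\alpha,\lambda kj]\,b[\alpha,\lambda].
\end{aligned}$$
One may think of $F$ and $B$ as forward and backward waves, joined by $J$. The primed noises are the terms that occur in their images under $\Lambda$.

Let $\varphi_m$ be $(-1)^m$ times a tent function supported in $[1/\varepsilon,3/\varepsilon]$, normalized so that
$$\sum\varphi_m^2=1,\qquad\sum(\varphi_m+\varphi_{m+1})^2\le C\varepsilon^2.$$
Put $F=\sum\varphi_mF_m$, and likewise for the other five maps. Also put
$$R(e)=qJ'(e\boxtimes X),\qquad\partial y=\sum_r(-q)^r\,y\,t_r,\qquad\partial^*b=\sum_r(-q)^r\,t_r^*b.$$
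Note that $R(e)$ depends only on $pep$. For $m\ge1/\varepsilon-4$, we may replace the coefficients in (2) by their limits $q$ and $(-q)^r$. The total change in the coefficients is $O(q^m)$, which is negligible below.

The symbol $\approx$ means equality up to $O(\varepsilon)$. The error is measured in $\|\cdot\|_\sharp$ for noises, in $|\cdot|$ for patterns, and in operator norm for other matrices.

**Lemma 5.** Each of the six maps sends a pattern $z$ to a noise of seminorm at most $C|z|$. In particular $\|R(e)\|_\sharp\le Cq|e|$. If $|y|,|e|,|b|\le C$, then
$$\Lambda F(y)\approx F'(y\boxtimes u)-F'(y(p\otimes1)),\tag{8}$$
$$\Lambda F(y\boxtimes u)\approx F'(y\boxtimes u\boxtimes u)-F'(y\boxtimes u)+R(\partial y),\tag{9}$$
$$\Lambda J(e)\approx F'\big(t_0^*(pep\boxtimes X)\big)-J'(ep),\tag{10}$$
$$\Lambda B(b^+)\approx B'(b)-B'(b^+)-R(\partial^*b^+)\qquad(b^+=b\boxtimes u).\tag{11}$$
Formula (11) also holds for $b^+=(e\boxtimes X)t_0$, with $J'(e)$ in place of $B'(b)$.

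*Proof.* **Bounds.** We may insert $p$ on the legs $\lambda$, because $x_m$ absorbs it. For $F',J,J',B,B'$, the norm of $\Gamma_m$ in Lemma 2 is then at most $q^2n^3$ times, respectively,
$$nd_{m-2}\|y\|^2,\quad d_{m-2}\|e\|^2,\quad nd_{m-3}\|e\|^2,\quad d_{m-3}\|b\|^2,\quad nd_{m-4}\|b\|^2.$$
In each case $\|\Gamma_m\|\le Cd_m|z|^2$. This proves five of the bounds, also for patterns depending on $m$.

The same estimate has two further consequences. Replacing $x_m$ by a tensor within $O(\varepsilon)$ that absorbs the same projections on $\alpha$ and $\lambda$ costs $O(\varepsilon)$. Shifting $m$ by one changes the sign, up to $O(\varepsilon)$.

**The map $F$.** Directly, $F_m(y)^tX=F'_m(y\boxtimes X)$. By (2) and (5),
$$x_m=(U_{m-1}\boxtimes X)p_m+\iota x',\qquad x'=p_{m-2}x',\quad\|x'\|\le C\varepsilon/\sqrt n.$$
The contribution of $\iota x'$ to $F_m(y)_{ij}$ is
$$q\sqrt n\,x'[\alpha,\mu\lambda]^*c_\mu\,(py)[\alpha i,\lambda j].$$
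By the second case of Lemma 2, its weighted sum over $m$ is $O(\varepsilon)$.

In the other contribution, factor out $X$ on the left. Use (3) to replace $p_m$ by $(p_{m-1}\otimes1)(1\otimes p_{m-2})$, and replace $U_{m-1}$ by $x_{m-1}$. The first case of Lemma 2 controls both errors. What remains is $XF'_{m-1}(y(p\otimes1))$. Therefore
$$F(y)\approx-XF'(y(p\otimes1)),$$
which gives the bound for $F$ and (8). Formula (9) follows from (8), (2) and the identity $F'_m(e\iota^*\boxtimes X)=J'_m(e\boxtimes X)$.

**The maps $J$ and $B$.** By (5), $p_{m+1}(x_m\boxtimes X)=x_{m+1}+O(\varepsilon)$. Hence
$$X^tJ(e)\approx-J'(ep),\qquad X^tB(b^+)\approx-B'(b^+).$$
Directly, $J_m(e)^tX=F'_m(t_0^*(pep\boxtimes X))$. This proves (10).

For (11), replace the last letter of $b^+$ by $X$, and expand the projection in $B_m(b^+)$ by (2). The term $p_m\otimes1$ contributes $B'_m(b)X^tX$, respectively $J'_m(e)X^tX$, to $B_m(b^+)^tX$. The other term contributes $-(d_{m-1}/d_m)J'_m(\iota^*b^+\boxtimes X)$. ∎

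Let $\xi_0=F(1)$, where $1$ is the empty pattern. By (9) and the cup rule, $\Lambda\xi_0\approx0$.

For $Y$ acting on $r$ legs, let $\operatorname{Tr}'$ be the partial trace over all legs but the last, and put
$$\Phi(Y)=\frac n{d_r}\operatorname{Tr}'(p_rY).$$
Then $\Phi(1)=1$, $\|\Phi\|\le2$, and $\Phi(1\otimes Y)=\Phi(Y)$. By (7), with $r=m-1$,
$$\mathbb E(F_m(1)^*F_m(y))=(1+O(\varepsilon))\frac n{d_r}\operatorname{Tr}'\big((p_{r-1}\otimes1)(u^{\boxtimes r})^*p_r\,y\,(p_{r-1}\otimes1)\big).$$
Using (5) and (6), we obtain
$$\mathbb E(\xi_0^*\xi_0)=1+O(\varepsilon),\qquad\mathbb E(\xi_0^*F(y))=\Phi\big((u^{\boxtimes r})^*y\big)+O(\sqrt\varepsilon\,|y|).\tag{12}$$
The main term does not depend on the padding. Equation (7) also gives
$$\mathbb E(\xi_0^*J(e))=\mathbb E(\xi_0^*B(b))=0,\tag{13}$$
since summing over the row index puts a cap on the last two left legs of $pe$ or $pb$.

### 4.3. A wave that carries the error

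For matrices $E$ with two right indices, put
$$\sigma E=(XE)^tX,\qquad\sigma'E=X^t(EX^t)^t.$$
Both maps have norm at most $2n$, and both $\sigma\sigma'$ and $\sigma'\sigma$ equal $\mathrm{id}+O(n^2\varepsilon)$. Moreover
$$\operatorname{tr}\sigma E=\operatorname{tr}\sigma'E=\operatorname{tr}(XEX^t).$$
We regard an element $a$ of type $(0,0)$ as the matrix $a1_n$. Then $\sigma a=X^taX$.

Define patterns of excess $0$ and $2$ by
$$[E]_k=XE\boxtimes u^{\boxtimes k},\qquad\langle E\rangle_k=(XEX^t)\boxtimes u^{\boxtimes k},$$
where $XEX^t$ is read as a column of type $(2,0)$. Both satisfy $|\cdot|\le C\|E\|$.

Let $A=D/\varepsilon$ and $a=\operatorname{tr}A$. With $D'=XX^t-1$, we have $XDX^t=D'+D'^2$ and $\operatorname{tr}D'=\operatorname{tr}D$. Hence $\operatorname{tr}\sigma A\approx a$. From now on, put
$$E=A+q^2\sigma A,\qquad E_-=q^2\sigma'E-(1+q^2)\operatorname{tr}\sigma E,\qquad W=A+q^2\sigma'A-(1+q^2)a.$$
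These matrices have norm at most $C$, and $\operatorname{tr}W\approx0$. Define
$$e=\langle E\rangle_0,\qquad b_k=(X\boxtimes e\boxtimes X)t_0\boxtimes u^{\boxtimes k},$$
$$y_k=[E]_k+[E_-]_{k+1},\qquad\omega_k=[W]_{k+1}+q^2[\sigma W]_k.$$
All these patterns satisfy $|\cdot|\le C$. The identities above give
$$E_-\approx q^2\sigma'A+q^4A-(1+q^2)^2a,\qquad q^2\sigma W\approx q^2\sigma A+q^4A-q^2(1+q^2)\sigma a.$$
Since $[\sigma a]_k\approx[a]_{k+1}$, it follows that
$$y_k\approx\omega_k+(1-q^4)\big([A]_k-[A]_{k+1}\big).\tag{14}$$

**Lemma 6.** We have $\Lambda(J(e)+F(y_0))\approx F'(y_1)-J'(e)$, and $R(\partial y_k)\approx R(\partial^*b_k)$ for $k\geq0$. Moreover $R(\partial y_k)$ and $R(\partial[A]_k)$ have seminorm $O(q^k+\varepsilon)$.

*Proof.* By the cup rule $J'(ep)\approx J'(e)$. By (2),
$$t_0^*(pep\boxtimes X)\approx p\big([E]_0-q\,\partial^*e\boxtimes X\big)(p\otimes1).$$
Up to $O(n\varepsilon)$, we have $t_0^*e=n[\operatorname{tr}\sigma E]_0$ and $t_1^*e=[\sigma'E]_0$. The other caps disappear by the cup rule. So the displayed pattern is $\approx p\,y_0(p\otimes1)$. Now (8) and (10) give the first assertion.

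Write $z\equiv z'$ if $|p(z-z')p|\le Cn\varepsilon$. This implies $R(z)\approx R(z')$. For $\|H\|\le C$, only the two cups touching $XH$ survive in $\partial[H]_k$. Therefore
$$\partial[H]_k\equiv(-q)^{k-1}\langle H\rangle_{k-1}+(-q)^k\langle\sigma H\rangle_k,$$
where terms with subscript $-1$ are omitted. This gives the seminorm bounds. Since $\langle\sigma a\rangle_k$ is approximately a cup on two left legs, it is $\equiv0$, and so $\langle\sigma E_-\rangle_k\equiv q^2\langle E\rangle_k$. Thus
$$\partial y_k\equiv(-q)^{k-1}\langle E\rangle_{k-1}+(-q)^k\langle\sigma E+E_-\rangle_k+(-q)^{k+3}\langle E\rangle_{k+1}.\tag{15}$$

On the other hand,
$$b_0[i_1i_2i_3i_4]=\sum_jX_{i_1j}(XEX^t)_{i_2i_3}X_{i_4j}.$$
Only five caps survive in $\partial^*b_k$. Using $X^tX\approx1\approx XX^t$, they give:

| $r$ | $k-1$ | $k$ | $k+1$ | $k+2$ | $k+3$ |
|---|---|---|---|---|---|
| $t_r^*b_k\equiv$ | $\langle E\rangle_{k-1}$ | $\langle\sigma E\rangle_k$ | $n\langle\operatorname{tr}\sigma E\rangle_k$ | $\langle\sigma'E\rangle_k$ | $\langle E\rangle_{k+1}$ |

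Since $nq=1+q^2$, their sum with weights $(-q)^r$ is the right side of (15). ∎

### 4.4. Cancellation

Let $K=\lceil\varepsilon^{-1/4}\rceil$.

**Lemma 7.** Let $k\le K$.

(a) If $z$ has type $(l,l)$ with $l\le k$, and $\|z\|\le C$, then
$$\|\Phi(z^*\omega_k)\|\le C\big(q^{\max(1,k-l)}+\varepsilon\big).$$

(b) If $k\ge l+6$, then $\|\operatorname{tr}\Phi(b_l^*b_k)\|\le Cn^2(q^{k-l-5}+\varepsilon)$.

(c) The noises $F'(\sum_{k=1}^K\omega_k)$ and $B'(\sum_{k=0}^{K-1}b_k)$ have seminorm at most $C\sqrt K$.

*Proof.* Let $t'_r$ be the cup with $r$ legs before it. The mirror image of (2) is
$$p_{k+2}=(1\otimes p_{k+1})\Big(1-\sum_{r=0}^k(-1)^r\frac{d_{k-r}}{d_{k+1}}\,t'_0\,t_r'^*\Big).\tag{16}$$
The $r$th summand has norm $O(q^r)$.

(a) Pad $z$ to $k+2$ legs and put $Y=z^*[W]_{k+1}$. Insert (16) in $\Phi(Y)$ and consider the terms separately.

* The identity term is $O(\varepsilon)$, because tracing the first leg produces $\operatorname{tr}(u^*XW)\approx0$.
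* For $1\le r<k-l$, the cap passes through both factors of $Y$. It is then killed by $1\otimes p_k\otimes1$, by cyclicity of the partial trace. The error is $O(q^r\varepsilon)$.
* The terms with $r\ge\max(1,k-l)$ total $O(q^{\max(1,k-l)})$.
* For $r=0$, trace the first leg and use $\sum_{i,l'}X_{il'}W_{l'j}X_{ij'}=(\sigma W)_{jj'}$. The contribution is $-(d_k/d_{k+2})\Phi(z^*[\sigma W]_k)+O(\varepsilon)$.

Since $d_k/d_{k+2}=q^2+O(q^{2k+4})$ and $\|\sigma W\|\le Cn$, the last contribution cancels that of $q^2[\sigma W]_k$ within the stated error.

(b) Here $b_l^*b_k$ acts on $k$ legs and has norm $O(n^2)$. Use the adjoint of (16) for $p_k$. If $r+6\le k-l$, the cup $t'_r$ passes through $b_k$ and then through $b_l^*$. It emerges on legs $r+5,r+6$, where $1\otimes p_{k-1}$ kills it. The remaining cups contribute $O(n^2q^{k-l-5})$.

In the identity term, the normalized trace over the first leg produces the column
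$$\frac1n\sum_{i_1,j}u_{i_1j}^*\,b_0[i_1i_2i_3i_4]\,u_{i_5j}.$$
Up to $O(n\varepsilon)$ in norm, this equals $n^{-1}e[i_2i_3]\,\delta_{i_4i_5}$. The cup $\delta_{i_4i_5}$ passes through the rest of $b_l^*$ and is killed by $p_{k-1}$. So the identity term is $O(n^2\varepsilon)$.

(c) For patterns padded to $m$ right legs, put
$$(z,y)_m=d_m^{-1}\operatorname{Tr}(p_mz^*p\,y\,p_m)\in\mathcal A.$$
Suppose that $y$ ends in $k$ letters $u$, and that only the last $l\le k$ left legs of $z$ are not padding. By (3), replace the middle projection by $(p\otimes1_l)(1\otimes p_k)$, where $1_l$ is the identity on $l$ legs. By (6), these two factors commute outwards and are absorbed by the projections $p_m$. Thus, for $m\le4/\varepsilon$,
$$(z,y)_m=\operatorname{tr}\Phi(z^*y)+O\big((q^{k-l}+\sqrt\varepsilon)\|z\|\|y\|\big).$$
Combine this with (a) and (b), using the trivial bound when $|k-l|<6$:
$$\|(\omega_l,\omega_k)_m\|+n^{-2}\|(b_l,b_k)_m\|\le C\big(2^{-|k-l|}+\sqrt\varepsilon\big).$$
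The sum over $k,l\le K$ is $O(K)$.

Finally, repeat the computation of $\Gamma_m$ in Lemma 5, retaining the projections on both sides of the pattern. It gives
$$\|F'(y\boxtimes u\boxtimes u)\|_\sharp^2\le C\max_m\|(y,y)_{m-2}\|,\qquad\|B'(b)\|_\sharp^2\le Cn^{-2}\max_m\|(b,b)_{m-4}\|,$$
with $m$ ranging over the support of $\varphi$. Since $\omega_{k+2}=\omega_k\boxtimes u\boxtimes u$, this proves (c). ∎

### 4.5. Proof of Proposition 4

Put $f_k=1-k/K$ and
$$\xi_1=J(e)+\sum_{k=0}^{K-1}f_k\big(F(y_k)+B(b_k)\big)+\frac{1-q^4}K\sum_{k=1}^KF([A]_k).$$
Then $\|\xi_1\|_\sharp\le CK$.

**The linear error.** By (9), the image under $\Lambda$ of the last sum, including its prefactor, telescopes to $O(1/K+\varepsilon)$. By Lemmas 5 and 6, the image of the other terms is
$$\frac1K\sum_{k=0}^{K-1}\big(F'(y_{k+1})-B'(b_k)-R(\partial y_k)\big)+O(K\varepsilon).$$
Now (14), Lemma 6 and Lemma 7(c) give
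$$\|\Lambda\xi_1\|_\sharp\le CK^{-1/2}.$$

**The covariance.** By (14), the total argument of $F$ in $\xi_1$ is
$$(1-q^4)[A]_0+\sum_{k<K} f_k\omega_k+O(K\varepsilon).$$
Equations (12) and (13), and Lemma 7(a) with $l=0$, give
$$\mathbb E(\xi_0^*\xi_1)=A+O(q+\varepsilon^{1/4}).$$

Let $\theta=\kappa\varepsilon=\varepsilon^{7/8}$ and $\xi'=\xi_0-\theta\xi_1$. Then $\|\xi'\|_\sharp\le C$ and $\|\Lambda\xi'\|_\sharp\le C\varepsilon$. Since $\xi'^t=(\Lambda\xi'-X^t\xi')X^{-1}$, also $\|\xi'^t\|_\sharp\le C$. Since $\theta K^2=O(\varepsilon^{3/8})$,
$$\mathbb E(\xi'^*\xi')=1-2\theta A+O\big(\theta(q+\varepsilon^{1/8})\big).$$

The last assertion of Lemma 2 applies to $\xi'^t$. It shows that $\mathbb E(\bar\xi'^*\bar\xi')$ is within $O(\varepsilon)$ of its trace, which equals $\tau(\xi'^*\xi')$. Also $\mathbb E(\xi'^*\bar\xi')=0$, because $c$ is circular. Therefore the noise $\xi=(1+\theta\tau(A))^{1/2}\xi'$ satisfies
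$$\mathbb E(\delta^*\delta)=1-\theta A+O\big(\theta(q+\varepsilon^{1/8})\big).$$
Here $\theta A=\kappa D$. The error is at most $\theta/20$ when $n$ is large and $\varepsilon$ is small, with absolute thresholds. The assertions about coefficients and size are clear from the construction. ∎

## 5. Proof of the Theorem

### 5.1. Halving the error

Let $X_0$ be real and equivariant, with $\|X_0^*X_0-1\|\le\varepsilon/2$. Put $\kappa=\varepsilon^{-1/8}$ and $s=2/(\kappa N)$. Using Proposition 4 with a fresh family at each step, define
$$X_{k+1}=(1-\tfrac s2)X_k+\sqrt s\,\delta_k\qquad(k<N).$$
This is possible as long as $D_k=X_k^*X_k-1$ has norm at most $\varepsilon$. Expanding gives
$$D_{k+1}=(1-s-s\kappa)D_k+\sqrt{s/2}\,\big(\Lambda\xi_k+(\Lambda\xi_k)^*\big)+s(Q_k-\mathbb EQ_k)+sr_k+O_{n,\varepsilon}(s^{3/2}),$$
where $Q_k=\delta_k^*\delta_k$ and $\|r_k\|\le\kappa\varepsilon/20$. Solving the recursion and applying Lemma 1,
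$$\|D_k\|\le\frac\varepsilon2e^{-\kappa ks}+\frac\varepsilon{20}+C\varepsilon\kappa^{-1/2}+O_{n,\varepsilon}(\sqrt s).$$

Take $\varepsilon$ below an absolute constant and then $N$ large. By induction $\|D_k\|\le\varepsilon$ throughout, and $\|D_N\|\le\varepsilon/4$. Moreover
$$\|X_N-X_0\|\le C\varepsilon^{1/16},\qquad\tau(G^*X_N)=(1-\tfrac s2)^N\tau(G^*X_0),$$
the first by Lemma 1(a) and the second because the increments are centred. Note that $(1-s/2)^N\ge1-\varepsilon^{1/8}$.

### 5.2. The embedding

Fix an absolute $\varepsilon$ small enough for §5.1, with $\sum_{j\ge0}(2^{-j}\varepsilon)^{1/8}\le1/2$. Start from the matrix given by Proposition 3 for $\varepsilon_0=\varepsilon/2$. Apply §5.1 successively with $\varepsilon,\varepsilon/2,\varepsilon/4,\dots$.

The resulting matrices converge in norm to a real equivariant $U\in M_n(\mathcal B)$ with $U^*U=1$. Since $\mathcal A$ is finite, $U$ is unitary. Also
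$$\operatorname{Re}\tau(G^*U)\ge c_0:=c_1/2,\tag{17}$$
where $c_0>0$ does not depend on $n$.

Let $P_m$ be the projection onto the invariant vectors of $v^{\boxtimes m}$. It is the image of $v^{\boxtimes m}$ under the Haar trace. Equivariance gives $\tau(U^{\boxtimes m})=P_m\tau(U^{\boxtimes m})$. Since $U$ is real and unitary, caps pass exactly through $U\boxtimes U$, and so $P_mU^{\boxtimes m}=P_m$. Hence $\tau(U^{\boxtimes m})=P_m$ for every $m$.

Thus $U$ and $v$ have the same joint distribution. The map $v_{ij}\mapsto U_{ij}$ extends to trace-preserving embeddings
$$C_r(O_n^+)\hookrightarrow\mathcal B,\qquad\mathcal L_n\hookrightarrow\mathcal A\cong L(\mathbb F_\infty)\subset L(\mathbb F_2).$$
Together with §2.1, this proves (A).

### 5.3. The entropy bound

We recall the definition of $h$ from [Ha, HJK1]. On $n^2$-tuples of self-adjoint $k\times k$ matrices, use the inner product $\langle Y,Y'\rangle=\sum\operatorname{tr}_k(Y_{ij}Y'_{ij})$. For a neighbourhood $\mathcal O$ of the law of $(U_{ij})$, let $\Gamma^{(k)}(\mathcal O)$ be the set of tuples with operator norms at most $2$ and law in $\mathcal O$. Let $N_k(\mathcal O,\rho)$ be the least number of unitary conjugacy orbits whose $\rho$-neighbourhoods cover this set. Then
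$$h(\mathcal L_n)=\sup_{\rho>0}\ \inf_{\mathcal O}\ \limsup_{k\to\infty}\ k^{-2}\log N_k(\mathcal O,\rho).$$
We may take $\mathcal O$ so small that all its microstates satisfy $\|Y\|_2\le2\sqrt n$.

The elements $g_{ij}=\sqrt{n/2}\,(G_{ij}+G_{ij}^*)$ are part of a free family of standard semicircular generators of $\mathcal A$. By (17),
$$\sum\tau(g_{ij}U_{ij})\ge\sqrt2\,c_0n^{3/2}.$$
Approximate the $U_{ij}$ in $L^2$ by self-adjoint polynomials in finitely many of these generators, truncated to $[-1,1]$ by functional calculus. Evaluate on independent GUE matrices, and let $g^{(k)}$ be the tuple corresponding to $g$. By Voiculescu's asymptotic freeness theorem, with probability tending to one there is $Y\in\Gamma^{(k)}(\mathcal O)$ with
$$\langle g^{(k)},Y\rangle\ge c_0n^{3/2},\qquad\|g^{(k)}\|_2\le2n.$$

Put $r=c_0/100$ and $N_k=N_k(\mathcal O,r\sqrt n)$. The group $U(k)$ has an $r$-net in operator norm with at most $(C/r)^{2k^2}$ elements. Hence $\Gamma^{(k)}(\mathcal O)$ is covered by $N_k(C/r)^{2k^2}$ balls of radius $7r\sqrt n$, with centres of norm at most $3\sqrt n$. With probability tending to one, some centre $Z$ therefore satisfies
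$$\langle g^{(k)},Z\rangle\ge c_0n^{3/2}/2.$$

For fixed $Z$, the left side is a centred Gaussian of variance $\|Z\|_2^2/k^2\le9n/k^2$. The union bound gives
$$1-o(1)\le N_k\,(C/r)^{2k^2}\exp\big(-c_0^2n^2k^2/72\big).$$
Consequently
$$h(\mathcal L_n)\ge\frac{c_0^2}{72}\,n^2-2\log(C/r).$$
For large $n$ this is at least $cn^2$, with $c=c_0^2/144$. Together with the finiteness theorem of [BV], this proves (B). ∎
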